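\documentclass[11pt,reqno]{article}
\usepackage{times,amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Vol}{Vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
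\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Uniqueness of tangent cones away from codimension two\\ for approximately stationary varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a stationary integral $m$-varifold has a unique tangent cone outside a set of Hausdorff dimension at most $m-2$, and that its blow-ups converge at a power rate. The multiplicity and the codimension are arbitrary, and a mean curvature in $L^q$ with $q>m$ is allowed. The proof applies the $L^2$ subspace approximation and the Reifenberg estimate of Naber and Valtorta to the points where the density converges slowly. The same method gives uniqueness away from codimension eight for area-minimizing hypersurfaces, and away from codimension four for minimizing harmonic maps into analytic targets. In these two cases it improves the almost everywhere theorems of Simon by a full dimension.
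\end{abstract}

\tableofcontents

\section{Introduction}

Let $V$ be an integral $m$-varifold in an open set $\Omega\subseteq\R^n$, where $2\le m<n$. We denote its weight measure by $\nu$ and its first variation by $\delta V$. We call $V$ \emph{approximately stationary} if $\delta V$ is a measure and there are $\cF>0$ and $\gamma\in(0,1]$ such that
\begin{equation}\label{eq_F}\tag{F}
\|\delta V\|(B_r(x))\le \cF\, r^{m-1+\gamma}\qquad\text{for all } B_r(x)\subseteq\Omega\,.
\end{equation}
Stationary varifolds, for which $\delta V=0$, are the main example.

Let $V_{x,r}$ be the image of $V$ under the map $p\mapsto (p-x)/r$. By monotonicity and Allard's compactness theorem \cite{All72,SimGMT}, every sequence $V_{x,r_i}$ with $r_i\to0$ has a subsequence which converges to a stationary integral cone. These limits are the tangent cones at $x$. It is a basic question whether they depend on the sequence, and we will study the set
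\begin{equation}
\cU(V)=\{x\in\Omega\ :\ V\text{ has more than one tangent cone at }x\}\,.
\end{equation}

A cone is called $k$-symmetric if it is invariant under the translations along a $k$-dimensional subspace. The associated strata are
\begin{equation}
\cS^k(V)=\{x\in\Omega\ :\ \text{no tangent cone at $x$ is $(k+1)$-symmetric}\}\,.
\end{equation}
For bounded mean curvature, Naber and Valtorta \cite{NV20} proved that $\cS^k(V)$ is $k$-rectifiable, and that at $\cH^k$-almost every point of $\cS^k(V)$ all tangent cones have a common $k$-plane of symmetry. On the top stratum $\cS^{m-1}(V)$ this says that almost every tangent cone is a union of half-planes whose common edge is uniquely determined. It leaves open whether the half-planes are uniquely determined. Under a multiplicity one hypothesis this goes back to Simon \cite{Sim93,Sim95b}. Our first result settles the question for arbitrary multiplicity. It also covers the points with a flat tangent cone, and its exceptional set is one dimension smaller than the question asks for.

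\begin{theorem}\label{th_intro}
Let $V$ be an integral $m$-varifold which satisfies \eqref{eq_F}. Then $\dim\cU(V)\le m-2$.
\end{theorem}

Here and below $\dim$ is the Hausdorff dimension. In Section \ref{s_main} we add a rate of convergence and deduce that $\cS^{m-1}(V)$ is covered by $C^{1,\alpha}$ submanifolds, up to dimension $m-2$. There we also state the results for area-minimizing hypersurfaces and harmonic maps. We do not prove uniqueness at every point.

\medskip
The proof has three parts. The first is a quantization estimate: the distance of the mass ratio from $\frac12\Z$ is bounded \emph{linearly} by a quadratic integral which measures the failure of $(m-1)$-symmetry. Hence a ball whose mass ratio exceeds the density at its center by a small amount $t$ fails to be $(m-1)$-symmetric by at least $ct$.

The second part is the central idea of \cite{NV17,NV18}: when a ball lacks symmetry, the drop of the monotone quantity controls the Jones numbers, and the discrete Reifenberg theorem turns this into a packing bound. In those papers the lack of symmetry is a fixed constant. We let it degenerate with $t$, and find that the points whose mass ratio drops by much less than $t$ pack like a set of dimension $m-2$.

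The third part is an induction on the drop. It takes about $\log(1/t)$ steps to reach the level $t$. At a point of $\cU(V)$, on the other hand, it takes at least $t^{-1/2}$ dyadic scales for a sequence of values $t\to0$. The cost of the induction is therefore too small to affect the dimension.

\subsection{Mean curvature and curved ambient spaces}

Suppose that $\delta V(X)=-\int\langle H,X\rangle\,d\nu$ with $H\in L^q(\nu)$ and $q>m$. The mass ratios are then locally bounded \cite[\S17]{SimGMT}, and H\"older's inequality gives \eqref{eq_F} locally, with $\gamma=1-m/q$. A varifold which is stationary in a smooth Riemannian manifold has locally bounded mean curvature once the manifold is isometrically embedded in $\R^n$. All our statements are local, so they apply in both situations. In the Riemannian case we always fix such an embedding and take $\gamma=1$.

\subsection{Uniqueness of tangent cones in the literature}

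Allard and Almgren proved uniqueness for $m=1$ in \cite{AA76}. In higher dimension, uniqueness holds when one tangent cone has multiplicity one and a smooth link. This was shown in \cite{AA81} under an integrability condition, and in general by Simon \cite{Sim83}, who introduced the \L ojasiewicz inequality to the subject. For cones with non-isolated singularities there are results for special cones or special classes of varifolds, among them \cite{Sim93,Sze,CES,MW,KMW}.

Simon also proved uniqueness at almost every point of the top-dimensional part of the singular set, for multiplicity one classes of minimal submanifolds \cite{Sim95b} and for minimizing maps into analytic targets \cite{Sim95a}. Thus the exceptional set is $\cH^{m-7}$-null for area-minimizing $m$-dimensional hypersurfaces, and $\cH^{n-3}$-null for such maps on $\R^n$. For area-minimizing currents of any codimension, uniqueness $\cH^{m-2}$-almost everywhere is due to De Lellis, Minter and Skorobogatova \cite{DMS} and to Krummel and Wickramasekera \cite{KW}.

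For general stationary integral varifolds in Euclidean space, the recent preprint \cite{OAI} bounds the dimension of the singular set by $m-1$. This gives $\dim\cU(V)\le m-1$. No bound on the singular set can give more, as two crossing planes show. With bounded mean curvature the singular set can even have positive $\cH^m$ measure \cite[6.1]{Bra}. In that class the only earlier general bound that we know is $\cH^m(\cU(V))=0$, which follows from rectifiability. We do not use \cite{OAI}.

Several of our tools have earlier sources. Theorem \ref{th_beta} and Lemma \ref{lemma_pack} adapt \cite[Section 6]{NV18}. Sorting points according to the scales at which their density drops is an idea of Cheeger and Naber \cite{CN}. Lemma \ref{lemma_const} is a relative of Allard's strong constancy lemma \cite{All86}, and the weak $L^1$ estimate is used in a similar way in \cite{DPR}. The idea of applying the \L ojasiewicz inequality on slices, which we follow in Section \ref{ss_cyl}, is Simon's \cite{Sim95a,Sim95b}.

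\section{Generalized varifolds: definition and monotonicity}

\subsection{Definition and examples}

Varifolds and harmonic maps can be treated together by a variant of the generalized varifolds of Ambrosio and Soner \cite{AS}. We identify a linear subspace with the orthogonal projection onto it. Balls are open, $B_r=B_r(0)$, and every ball on which we integrate is assumed to have closure in $\Omega$.

\begin{definition}
Let $1\le m<n$. A \emph{generalized $m$-varifold} $V=(\nu,N)$ in $\Omega$ consists of a Radon measure $\nu$ and a measurable field $N$ of symmetric nonnegative $n\times n$ matrices with $\tr N=n-m$. Its first variation is
\begin{equation}
\delta V(X)=\int\big(\dv X-\tr(N\,DX)\big)\,d\nu\,,\qquad X\in C^1_c(\Omega,\R^n)\,.
\end{equation}
For a vector $v$ and a subspace $P$ we write $|v|_N^2=\langle Nv,v\rangle$ and $|P|_N^2=\tr(NP)$.
\end{definition}

Note that $|\cdot|_N$ is a seminorm, that $|v|_N^2\le n|v|^2$, and that $|v|_N\le|v|\,|P|_N$ for $v\in P$. The blow-up $V_{x,r}$ has measure $\nu_{x,r}(A)=r^{-m}\nu(x+rA)$ and matrix field $p\mapsto N(x+rp)$, which we still call $N$. If $V$ satisfies \eqref{eq_F}, then so does $V_{x,r}$, with constant $\cF r^\gamma$.

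\begin{example}
An integral varifold is a generalized varifold, with $N$ the projection onto the approximate normal space. We then write $T=\mathrm{Id}-N$ for the tangent plane.
\end{example}

\begin{example}\label{ex_maps}
Let $u:\Omega\to\cN$ be a stationary harmonic map, with $n\ge3$. Put $m=n-2$ and
\[
\nu=|\nabla u|^2\,dx\,,\qquad N_{ab}=2\langle\partial_au,\partial_bu\rangle/|\nabla u|^2\,.
\]
Then $|v|_N^2\,d\nu=2|\partial_vu|^2dx$, and the stationarity equation reads $\delta V=0$. So \eqref{eq_F} holds with $\cF=\gamma=1$. The blow-up $V_{x,r}$ corresponds to the map $u_{x,r}(p)=u(x+rp)$.
\end{example}

From now on every generalized varifold is assumed to satisfy \eqref{eq_F}.

\subsection{Monotonicity and a criterion for uniqueness}

Fix a smooth function $\phi$ on $[0,\infty)$ with $\phi'<0$ on $[0,1)$, $\phi=0$ on $[1,\infty)$, and $\int_{\R^m}\phi(|p|^2)\,dp=1$. Set
\begin{equation}
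\theta(x,r)=\int\phi(|p|^2)\,d\nu_{x,r}\,,\qquad
\hat\theta(x,r)=\theta(x,r)+\frac{1+\phi(0)}{\gamma}\,\cF r^\gamma\,,
\end{equation}
and let $W(x,r)=\hat\theta(x,20r)-\hat\theta(x,r)$.

\begin{lemma}\label{lemma_mono}
The function $\hat\theta(x,\cdot)$ is increasing, and there is $C_0=C_0(n)$ such that
\begin{gather}
\int_{B_5}|p|_N^2\,d\nu_{x,r}+\cF r^\gamma\le C_0W(x,r)\,,\qquad \nu_{x,r}(B_5)\le C_0\,\hat\theta(x,10r)\,,\label{eq_W}\\
\int_a^bW(x,r)\,\frac{dr}{r}\le3\big(\hat\theta(x,20b)-\hat\theta(x,a)\big)\,.\label{eq_Wsum}
\end{gather}
\end{lemma}

\begin{proof}
For $f\in C^1_c$ and $X=fp$ we have $\dv X-\tr(N\,DX)=mf+p\cdot\nabla f-\langle Np,\nabla f\rangle$. Therefore
\begin{equation}\label{eq_der}
r\partial_r\int f\,d\nu_{x,r}=-\int(mf+p\cdot\nabla f)\,d\nu_{x,r}
=-\int\langle Np,\nabla f\rangle\,d\nu_{x,r}-\delta V_{x,r}(fp)\,.
\end{equation}
For $f=\phi(|p|^2)$ the last term is at most $\phi(0)\cF r^\gamma$ in absolute value, so
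\[
r\partial_r\hat\theta(x,r)\ge2\int|\phi'(|p|^2)|\,|p|_N^2\,d\nu_{x,r}+\cF r^\gamma\,.
\]
Both $\phi$ and $|\phi'|$ are bounded below on $[0,1/4]$. The bound on $\phi$ gives the mass estimate in \eqref{eq_W}, and integration over $[10r,20r]$ gives the other one. The left side of \eqref{eq_Wsum} equals $\int_b^{20b}\hat\theta\,\frac{dr}r-\int_a^{20a}\hat\theta\,\frac{dr}r$, and $\log20<3$.
\end{proof}

We define the density and the \emph{density excess} by
\begin{equation}
\Theta(x)=\lim_{r\to0}\hat\theta(x,r)\,,\qquad\cE(x,r)=\hat\theta(x,r)-\Theta(x)\,.
\end{equation}
It is well known that a mild decay of $\cE$ implies uniqueness.

\begin{lemma}\label{lemma_dini}
Suppose that $\cE(x,r)=O(|\log r|^{-a})$ as $r\to0$, for some $a>1$. Then $\nu_{x,r}$ converges to a measure $\nu_x$. If $V$ is integral, its tangent cone at $x$ is unique. In Example \ref{ex_maps}, the tangent map at $x$ is unique.

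If $\cE(x,r)=O(r^{2\alpha})$ with $\alpha>0$, then for small $r$ and all $f\in C^1(\R^n)$ vanishing outside $B_5$,
\begin{equation}\label{eq_rate}
\Big|\int f\,d\nu_{x,r}-\int f\,d\nu_x\Big|\le C_x\,r^\alpha\|f\|_{C^1}\,.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq_der}, \eqref{eq_W} and the Cauchy--Schwarz inequality, for small $r$ we have
\[
\Big|r\partial_r\int f\,d\nu_{x,r}\Big|\le C_x\|f\|_{C^1}W(x,r)^{1/2}\,.
\]
In Example \ref{ex_maps} we also have $\|r\partial_ru_{x,r}\|_{L^2(B_5)}=\|p\cdot\nabla u_{x,r}\|_{L^2(B_5)}\le CW(x,r)^{1/2}$. By \eqref{eq_Wsum}, the integral of $W^{1/2}\frac{dr}r$ over $\{2^i\le\log(1/r)\le2^{i+1}\}$ is at most $C_x2^{i/2}2^{-ai/2}$, which is summable in $i$. This gives convergence on $B_5$, and by scaling on every ball. Tangent cones of an integral varifold are integral, so they are determined by their weight measures. If $\cE=O(r^{2\alpha})$, then $W^{1/2}=O(r^\alpha)$, and \eqref{eq_rate} follows by integration.
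\end{proof}

\subsection{Quantitative symmetry}

\begin{definition}
For a subspace $P$, and for an integer $l$, the \emph{symmetry defects} are
\begin{equation}
D_P(x,r)=\int_{B_4}\big(|p|_N^2+|P|_N^2\big)\,d\nu_{x,r}+\cF r^\gamma\,,\qquad D_l(x,r)=\min_{\dim P=l}D_P(x,r)\,.
\end{equation}
\end{definition}

\begin{remark}\label{rem_sym}
Let $V$ be integral. Suppose that $r_i\to0$, $V_{x,r_i}\to\bC$, $P_i\to P$ and $D_{P_i}(x,r_i)\to0$. Then $NP=0$ almost everywhere on the cone $\bC$. Hence $\int\partial_vf\,d\|\bC\|=\delta\bC(fv)=0$ for all $v\in P$ and $f\in C_c^1$, and $\bC$ is invariant along $P$. The same holds for tangent maps, by lower semicontinuity.
\end{remark}

The following sets will play the role that the quantitative strata play in \cite{NV18}.

\begin{definition}\label{def_L}
Let $0\le k<m$, $\sigma\in[1,2)$, $L\ge1$ and $r_0>0$. We denote by $\cL^k_{\sigma,L,r_0}$ the set of points $x\in\Omega$ with $\dist(x,\partial\Omega)>20r_0$ and $\cE(x,r_0)\le1$ such that
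\begin{equation}\label{eq_loj}
\cE(x,r)^\sigma\le L\,D_{k+1}(x,r)\qquad\text{for all }r\in(0,r_0]\,.
\end{equation}
The union of these sets over all $\sigma$, $L$ and $r_0$ is denoted by $\cL^k$.
\end{definition}

These sets grow when $\sigma$ or $L$ increases and when $r_0$ decreases. So $\cL^k$ is the union of countably many of them.

\section{Main theorems}\label{s_main}

We begin with the full version of Theorem \ref{th_intro}.

\begin{theorem}\label{th_var}
Let $V$ be an integral $m$-varifold in $\Omega\subseteq\R^n$, $2\le m<n$, which satisfies \eqref{eq_F}.
\begin{enumerate}[i)]
\item For every $x$ outside a set of dimension at most $m-2$, the tangent cone at $x$ is unique and \eqref{eq_rate} holds for some $\alpha=\alpha(x)>0$.
\item For each $\epsilon>0$ there is $\alpha=\alpha(n,\gamma,\epsilon)>0$ such that \eqref{eq_rate} holds with this exponent outside a set of dimension at most $m-2+\epsilon$.
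\end{enumerate}
\end{theorem}

The rate improves the rectifiability of the top stratum.

\begin{corollary}\label{cor_C1a}
For $V$ as above, there are countably many $(m-1)$-dimensional submanifolds $\Gamma_i$ of class $C^{1,\alpha_i}$, $\alpha_i>0$, such that $\dim\big(\cS^{m-1}(V)\setminus\bigcup_i\Gamma_i\big)\le m-2$.
\end{corollary}

The exceptional set is smaller when the most symmetric tangent cones are regular. We call a point $x\in\spt V$ \emph{$k$-tame} if the following holds: whenever a tangent cone at $x$ is invariant along a $(k+1)$-plane $P$, it is a smooth embedded submanifold of multiplicity one outside $P$. Nothing is required of the tangent cones with fewer symmetries.

\begin{theorem}\label{th_tame}
Let $V$ be a stationary integral $m$-varifold in a smooth Riemannian manifold, and let $0\le k\le m-3$. Then the $k$-tame points of $\cU(V)$ form a set of dimension at most $k$.
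\end{theorem}

\begin{corollary}\label{cor_hyp}
Let $V$ be the varifold of a locally area-minimizing integral $m$-current without boundary in a smooth Riemannian manifold of dimension $m+1$, where $m\ge8$. Then $\dim\cU(V)\le m-8$.
\end{corollary}

\begin{theorem}\label{th_maps}
Let $u:\Omega\subseteq\R^n\to\cN$ be energy minimizing, where $n\ge4$ and $\cN$ is a closed real-analytic Riemannian manifold. Then $u$ has a unique tangent map outside a set of dimension at most $n-4$.
\end{theorem}

No integrability is assumed in the last three statements. For targets which are only smooth, uniqueness can fail even at an isolated singularity \cite{Whi}.

All these results come from one covering estimate. It says that the points of $\cL^k$ where the density converges slowly behave almost like a $k$-dimensional set.

\begin{theorem}\label{th_cover}
There is $C_1=C_1(n)\ge2$ with the following property. Let $V$ be a generalized varifold, let $x_0\in\R^n$ and $t\in(0,1]$, let $J\ge1$ be an integer, and set $I=C_1L\,t^{1-\sigma}\log_2(2/t)$. Then the set
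\begin{equation}\label{eq_slow}
\big\{x\in\cL^k_{\sigma,L,r_0}\cap B_{r_0}(x_0)\ :\ \cE(x,2^{-J}r_0)\ge t\big\}
\end{equation}
can be covered by at most $\big(C_1(1+J/I)\big)^{I}\,2^{kJ}$ balls of radius $2^{-J}r_0$.
\end{theorem}

In Section \ref{s_dens} we verify \eqref{eq_loj} in each of the three settings. Section \ref{s_reif} recalls the Reifenberg theorem, and Section \ref{s_proof} contains the covering argument and the proofs of the statements above.

\section{Quantitative density theorems}\label{s_dens}

In this section $P$ is a subspace of dimension $l$, with $1\le l\le m-1$, and $d=m-l$. We write
\[
p=y+z\in P\oplus P^\perp\,,\qquad\rho=|z|\,,\qquad\omega=z/\rho\,,\qquad\pi(p)=(y,\rho)\,.
\]
We also fix the cylinder $U=\{(y,\rho):|y|<2,\ 1/2<\rho<3\}\subset\R^{l+1}$. The closure of $\pi^{-1}(U)$ is contained in $B_4$. Since $|z|_N\le|p|_N+|y|\,|P|_N$, we have
\begin{equation}\label{eq_z}
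\int_{B_4}\big(|z|_N^2+|P|_N^2\big)\,d\nu\le C\,D_P(0,1)\,.
\end{equation}

\subsection{Moving the density away from the plane of symmetry}

We will have no information on the structure of $V$ near $P$. The first lemma shows that none is needed to compute $\theta$.

\begin{lemma}\label{lemma_move}
There is a function $\psi\in C^\infty_c(U)$, depending only on $m$ and $l$, such that
\begin{equation}\label{eq_psi}
\int_0^\infty\psi(y,\rho)\rho^{d-1}d\rho=\int_0^\infty\phi(|y|^2+\rho^2)\rho^{d-1}d\rho\qquad\text{for all }y\,,
\end{equation}
and such that every generalized $m$-varifold satisfies
\begin{equation}
\Big|\theta(0,1)-\int\psi\circ\pi\,d\nu\Big|\le C(n)\,D_P(0,1)\,.
\end{equation}
\end{lemma}

\begin{proof}
Choose $b\in C_c^\infty((1,2))$ with $\int b\rho^{d-1}d\rho=1$, and let $\psi$ be $b(\rho)$ times the right side of \eqref{eq_psi}. Put $g(y,\rho)=\phi(|y|^2+\rho^2)-\psi(y,|\rho|)$ and
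\[
Y(y,\rho)=\int_0^1s^{d-1}g(y,s\rho)\,ds\,.
\]
Then $d\cdot Y+\rho\,\partial_\rho Y=g$. The function $Y$ is smooth and even in $\rho$, so $\rho^{-1}\partial_\rho Y$ is bounded. By \eqref{eq_psi}, it vanishes unless $|y|\le1$ and $|\rho|\le2$.

Consider the field $X=(Y\circ\pi)\,z\in C^1_c(B_4,\R^n)$. Since $\tr(NP^\perp)=n-m-|P|_N^2$, we have
\[
\dv X-\tr(N\,DX)=g+Y|P|_N^2-\big\langle Nz,\ \nabla_yY+\rho^{-1}\partial_\rho Y\,z\big\rangle\,.
\]
The last two terms are bounded by $C(|z|_N^2+|P|_N^2)$. We integrate and use \eqref{eq_z} together with $|\delta V(X)|\le C\cF$.
\end{proof}

For an integral varifold we will compute $\int\psi\circ\pi\,d\nu$ by slicing with $\pi$. On $\pi^{-1}(U)$ let $\hat P=P+\omega\otimes\omega$. This is the projection onto $P\oplus\R\omega$, and $D\pi$ is $\hat P$ followed by an isometry. The matrix $\hat PN\hat P$ has eigenvalues in $[0,1]$ and trace $|\hat P|_N^2$. Thus the $(l+1)$-dimensional Jacobian $\cJ$ of $\pi$ along $V$ satisfies $\cJ^2=\det(\mathrm{Id}-\hat PN\hat P)\ge1-|\hat P|_N^2$. With \eqref{eq_z} we get
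\begin{equation}\label{eq_jac}
0\le1-\cJ\le|\hat P|_N^2\,,\qquad\int_{\pi^{-1}(U)}|\hat P|_N^2\,d\nu\le C\,D_P(0,1)\,.
\end{equation}

\subsection{Quantization of the density}

An $(m-1)$-symmetric integral cone is a finite sum of half-planes, so its density lies in $\frac12\Z$. We need a stable form of this fact.

\begin{proposition}\label{prop_quant}
Every integral $m$-varifold with \eqref{eq_F} and $m\geq2$ satisfies
\begin{equation}\label{eq_quant}
\dist\big(\theta(x,r),\tfrac12\Z\big)\le C(n)\,D_{m-1}(x,r)\,.
\end{equation}
\end{proposition}

\begin{remark}
The exponent is optimal. At a point of a smooth minimal submanifold where the second fundamental form does not vanish, $\theta-1$ and the integral in $D_{m-1}$ are both of order $r^2$, and $\cF$ can be taken arbitrarily small. A bound by $D_{m-1}^{1/2}$ would not be enough for us, since it corresponds to the excluded value $\sigma=2$ in \eqref{eq_loj}.
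\end{remark}

The number of sheets of $V$ over a point of $U$ is an integer, and we will see that it is almost constant in a weak sense. The next lemma uses these two facts without any loss in the exponent.

\begin{lemma}\label{lemma_const}
Let $U\subset\R^m$, $m\ge2$, be bounded, open and connected, and let $\psi_0\in C_c^\infty(U)$ satisfy $\int\psi_0=1$. Suppose that $Q\in L^1(U)$ takes integer values and that
\begin{equation}\label{eq_weak}
\Big|\int Q\dv Y\Big|\le\epsilon\,\|Y\|_{C^1}\qquad\text{for all }Y\in C_c^\infty(U,\R^m)\,.
\end{equation}
Then the number $c=\int Q\psi_0$ satisfies $\dist(c,\Z)\le C(U,\psi_0)\,\epsilon$.
\end{lemma}

\begin{proof}
Fix a ball $B$ and a function $\chi\in C_c^\infty(U)$ which equals $1$ on the concentric ball $2B$. If $\zeta$ is smooth and supported in $\spt\chi$, then $\zeta-\psi_0\int\zeta$ has integral zero. So it is the divergence of some $Y\in C_c^\infty(U,\R^m)$ with $\|Y\|_{C^1}\le C\|\zeta\|_{C^1}$. (On a cube one integrates in one variable at a time. The general case follows with a finite chain of cubes and a partition of unity.) Hence
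\begin{equation}\label{eq_smooth}
\Big|\int(Q-c)\zeta\Big|\le C\epsilon\|\zeta\|_{C^1}\,.
\end{equation}

By \eqref{eq_weak} and the Hahn--Banach and Riesz theorems, $\partial_aQ$ is a measure plus the divergence of a vector measure, both of total variation at most $C\epsilon$. So the function $g=\chi(Q-c)$ satisfies on $\R^m$
\[
\partial_ag=\sum_b\partial_bM_{ab}+M_a+(Q-c)\partial_a\chi\,,
\]
where $M_{ab}$ and $M_a$ are measures supported in $\spt\chi$, of total variation at most $C\epsilon$.

Let $K=(K_a)$ be the gradient of the fundamental solution of the Laplacian, and let a superscript $s$ denote mollification at scale $s$. Since $g^s=\sum_aK_a*\partial_ag^s$, we have
\[
g^s=\sum_{a,b}\partial_b\big(K_a*M_{ab}^s\big)+\sum_aK_a*M_a^s+\sum_aK_a^s*\big((Q-c)\partial_a\chi\big)\,.
\]
The first sum is bounded by $C\epsilon$ in weak $L^1$, by the Calder\'on--Zygmund theorem \cite[Chapter II]{Ste}. The second is bounded by $C\epsilon$ in $L^1(B)$, because $K$ is locally integrable. For small $s$ the third is bounded by $C\epsilon$ at each point of $B$. This follows from \eqref{eq_smooth}, because $\nabla\chi=0$ on $2B$ and $K$ is smooth away from the origin.

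As $s\to0$ we have $g^s\to Q-c$ in $L^1(B)$. Therefore
\[
\big|\{w\in B:|Q(w)-c|>\tau\}\big|\le C\epsilon/\tau\qquad\text{for all }\tau>0\,.
\]
If $\tau<\dist(c,\Z)$, the set on the left has full measure in $B$. So $\dist(c,\Z)\le C\epsilon/|B|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_quant}]
By scaling we may take $x=0$ and $r=1$. Let $\dim P=m-1$ and $D=D_P(0,1)$. For $w\in U\subset\R^m$, let $Q(w)$ be the number of points of $V$ in $\pi^{-1}(w)$, counted with multiplicity. By the area formula $Q$ is an integrable function with integer values, and $\int Q\zeta=\int(\zeta\circ\pi)\,\cJ\,d\nu$ for $\zeta\in C_c(U)$. By \eqref{eq_jac},
\begin{equation}\label{eq_count}
\Big|\int Q\zeta-\int\zeta\circ\pi\,d\nu\Big|\le CD\|\zeta\|_{C^0}\,.
\end{equation}

Given $Y=(Y',Y_m)\in C_c^\infty(U,P\times\R)$, define $X=Y'\circ\pi+(Y_m\circ\pi)\,\omega$. This is a smooth field with compact support in $\pi^{-1}(U)$. Since $D\omega=\rho^{-1}(\mathrm{Id}-\hat P)$, we have
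\[
DX=A+\rho^{-1}Y_m\,(\mathrm{Id}-\hat P)\,,
\]
where $A=\hat PA\hat P$ is the matrix $DY$ transported to $P\oplus\R\omega$. There are no mixed blocks, and for this reason the errors are quadratic. Indeed $|\tr(NA)|=|\tr(\hat PN\hat PA)|\le|A|\,|\hat P|_N^2$, and $\tr\big(T(\mathrm{Id}-\hat P)\big)=|\hat P|_N^2$ because $T$ and $\hat P$ both have rank $m$. Hence
\[
\big|\tr(T\,DX)-(\dv Y)\circ\pi\big|\le C\|Y\|_{C^1}|\hat P|_N^2\,.
\]
We integrate this and use \eqref{eq_F}, \eqref{eq_jac} and \eqref{eq_count}. The result is \eqref{eq_weak} with $\epsilon=CD$.

Let $\psi$ be the function of Lemma \ref{lemma_move}. Here $d=1$, so $\int\psi=1/2$ by \eqref{eq_psi}. Lemma \ref{lemma_const} with $\psi_0=2\psi$ shows that $\int Q\psi$ is within $CD$ of $\frac12\Z$. By \eqref{eq_count} and Lemma \ref{lemma_move}, so is $\theta(0,1)$.
\end{proof}

\begin{corollary}\label{cor_L}
For $V$ as in Proposition \ref{prop_quant}, there is $L=L(n,\gamma)$ such that every $x\in\Omega$ belongs to $\cL^{m-2}_{1,L,r_0}$ for some $r_0=r_0(x)>0$.
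\end{corollary}

\begin{proof}
For small $r$ we have $\cE(x,r)\le\dist(\hat\theta(x,r),\frac12\Z)$. If $\Theta(x)\in\frac12\Z$, this is an equality once $\cE\le1/4$. Otherwise the right side has a positive limit and the left side tends to zero. It remains to use \eqref{eq_quant} and $|\hat\theta-\theta|\le C\gamma^{-1}D_{m-1}$.
\end{proof}

\subsection{Cylinders with a smooth link}\label{ss_cyl}

When $d\ge2$ the slices of an integral varifold have positive dimension. In place of integrality we then use the \L ojasiewicz--Simon inequality, in the following two forms.

\begin{theorem}[{\cite[Theorem 3]{Sim83}, \cite[Chapter 3]{Sim96}}]\label{th_LS}\
\begin{enumerate}[i)]
\item Let $\Sigma$ be a smooth closed minimal submanifold of a round sphere. There are $C$ and $\kappa\in(0,1]$ such that every normal graph $\Sigma'$ over $\Sigma$ with sufficiently small $C^3$ norm satisfies
\[
|\Vol(\Sigma')-\Vol(\Sigma)|\le C\|H_{\Sigma'}\|_{L^2}^{1+\kappa}\,,
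\]
where $H_{\Sigma'}$ is the mean curvature in the sphere.
\item Let $h:S^2\to\cN$ be a smooth harmonic map into a closed real-analytic Riemannian manifold. There are $C$ and $\kappa\in(0,1]$ such that every $h':S^2\to\cN$ sufficiently $C^3$-close to $h$ satisfies
\[
\Big|\int_{S^2}|\nabla h'|^2-\int_{S^2}|\nabla h|^2\Big|\le C\|\tau(h')\|_{L^2}^{1+\kappa}\,,
\]
where $\tau(h')$ is the tension field.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop_tame}
In the setting of Theorem \ref{th_tame}, every $k$-tame point belongs to $\cL^k$.
\end{proposition}

\begin{proof}
Suppose that $x$ is $k$-tame and $x\notin\cL^k$. Then there are radii $r_i\to0$ and $(k+1)$-planes $P_i$ such that the numbers $\Delta_i=D_{P_i}(x,r_i)$ satisfy
\begin{equation}\label{eq_contra}
\cE(x,r_i)^{2-1/i}>i\,\Delta_i\,.
\end{equation}
In particular $\Delta_i\to0$. We will find $b>1/2$ such that, along a subsequence,
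\begin{equation}\label{eq_goal}
\cE(x,r_i)\le C\Delta_i^{\,b}\,.
\end{equation}
This contradicts \eqref{eq_contra} for large $i$. In this proof constants may depend on anything but $i$ and the slice.

Pass to a subsequence so that $P_i\to P$ and $V_i=V_{x,r_i}$ converges to a cone $\bC$. After rotations which tend to the identity we may assume that $P_i=P$. By Remark \ref{rem_sym} and tameness, $\bC$ is the product of $P$ with the multiplicity one cone over a smooth closed minimal submanifold $\Sigma$ of the unit sphere of $P^\perp$. Here $l=k+1$ and $\dim\Sigma=d-1\ge1$. By Allard's regularity theorem \cite{All72} and Schauder estimates, on compact subsets of $\R^n\setminus P$ the $V_i$ are eventually smooth submanifolds of multiplicity one, and they converge to $\bC$ in $C^\infty$.

The functions $Np$ and $NP$ on $V_i\cap\pi^{-1}(U)$ have $L^2$ norm at most $\Delta_i^{1/2}$, and their derivatives of each order are uniformly bounded. Fix $s>0$ so small that $b=(\frac12-s)(1+\kappa)>\frac12$, where $\kappa$ is the exponent of $\Sigma$ in Theorem \ref{th_LS}. Put $\xi_i=\Delta_i^{1/2-s}$. By interpolation,
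\begin{equation}\label{eq_interp}
\|Np\|_{C^1}+\|NP\|_{C^1}\le C\xi_i\qquad\text{on }V_i\cap\pi^{-1}(\spt\psi)\,.
\end{equation}
The mean curvature $H_i$ of $V_i$ in $\R^n$ satisfies $|H_i|\le Cr_i\le C\Delta_i$.

For $w=(y,\rho)\in\spt\psi$, the slice $\Sigma_{i,w}=V_i\cap\pi^{-1}(w)$ lies in the sphere $\pi^{-1}(w)$. The rescaled slices $\rho^{-1}(\Sigma_{i,w}-y)$ converge smoothly to $\Sigma$, uniformly in $w$. We claim that the mean curvature $H'$ of $\Sigma_{i,w}$ in that sphere is $O(\xi_i)$.

Let $v_1,\dots,v_l$ be an orthonormal basis of $P$, and let $\mathrm{II}$ be the second fundamental form of $V_i$. Let $X$ be one of the constant fields $v_a$ or the position field $p$. For a unit tangent vector $v$ we have $N\partial_vX=0$, so by \eqref{eq_interp}
\[
\mathrm{II}(v,TX)=N\partial_v(TX)=-N\partial_v(NX)=O(\xi_i)\,.
\]
At each point $\omega$ is a bounded linear combination of these fields, so $\mathrm{II}(v,T\omega)$ and $N\omega$ are $O(\xi_i)$ too. The vectors $Tv_1,\dots,Tv_l,T\omega$ are almost orthonormal and span the orthogonal complement of $T\Sigma_{i,w}$ in $T$. Thus the trace of $\mathrm{II}$ over $T\Sigma_{i,w}$ is $H_i+O(\xi_i)=O(\xi_i)$. This trace equals $N\big(H'-(d-1)\omega/\rho\big)$, and therefore $NH'=O(\xi_i)$. Moreover $H'$ is bounded and orthogonal to $T\Sigma_{i,w}$, $P$ and $\omega$. So its products with $Tv_a$ and $T\omega$ are $O(\xi_i)$, which gives $TH'=O(\xi_i)$. The claim follows.

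Theorem \ref{th_LS} now gives $\Vol(\Sigma_{i,w})=\rho^{d-1}\Vol(\Sigma)+O(\Delta_i^{\,b})$. By Lemma \ref{lemma_move}, \eqref{eq_jac} and the coarea formula,
\[
\theta(x,r_i)=\int_U\psi(w)\Vol(\Sigma_{i,w})\,dw+O(\Delta_i)=\Vol(\Sigma)\int_U\psi\,\rho^{d-1}dw+O(\Delta_i^{\,b})\,.
\]
Letting $i\to\infty$ shows that the constant on the right is $\Theta(x)$. Since $\hat\theta-\theta=O(\Delta_i)$, we obtain \eqref{eq_goal}.
\end{proof}

\begin{proposition}\label{prop_maps}
In the setting of Theorem \ref{th_maps}, every $x\in\Omega$ belongs to $\cL^{n-4}$.
\end{proposition}

\begin{proof}
As before, we assume \eqref{eq_contra} and prove \eqref{eq_goal}. Now $m=n-2$, $l=n-3$ and $d=1$. After rotations we may assume that $P_i=P$. By Luckhaus' compactness theorem \cite{Luc}, a subsequence of $u_i=u_{x,r_i}$ converges strongly in $H^1_{loc}$ to a minimizing tangent map, and this map is invariant along $P$. Its singular set is invariant under dilations and under translations along $P$. It also has dimension at most $n-3$ by \cite{SU}, so it is contained in $P$. Thus the limit has the form $h(\omega)$ for a smooth harmonic map $h:S^2\to\cN$. By the $\epsilon$-regularity theorem of \cite{SU}, the convergence is smooth away from $P$.

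On $\pi^{-1}(U)$ the functions $\nabla_yu_i$ and $\partial_\rho u_i$ have $L^2$ norm at most $C\Delta_i^{1/2}$, by \eqref{eq_z}. Choose $s$, $b$ and $\xi_i$ as in the previous proof, using the exponent of $h$. By interpolation these functions are $O(\xi_i)$ in $C^1$ on $\pi^{-1}(\spt\psi)$. Put $h_{i,w}(\omega)=u_i(y+\rho\omega)$. In cylindrical coordinates, the harmonic map equation says that $\tau(h_{i,w})$ is the component tangent to $\cN$ of
\[
-\rho^2\Big(\sum_a\partial_{y_a}^2u_i+\partial_\rho^2u_i+\frac2\rho\,\partial_\rho u_i\Big)\,.
\]
Hence $\tau(h_{i,w})=O(\xi_i)$ for $w\in\spt\psi$. By Lemma \ref{lemma_move} and Theorem \ref{th_LS},
\[
\theta(x,r_i)=\int_U\psi(w)\int_{S^2}|\nabla h_{i,w}|^2\,dw+O(\Delta_i)=\int_U\psi\cdot\int_{S^2}|\nabla h|^2+O(\Delta_i^{\,b})\,,
\]
and \eqref{eq_goal} follows in the same way.
\end{proof}

\section{Reifenberg theorem}\label{s_reif}

For a finite measure $\mu$ on $\R^n$, the $k$-dimensional Jones number is given by
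\begin{equation}
\beta^k_\mu(x,r)^2=\min_{A}\ r^{-k-2}\int_{B_r(x)}\dist(y,A)^2\,d\mu(y)\,,
\end{equation}
where $A$ ranges over the affine $k$-planes. We need the discrete Reifenberg theorem of Naber and Valtorta only for balls of equal radii. We write $\omega_k$ for the volume of the unit ball of $\R^k$.

\begin{theorem}[{\cite[Theorem 3.4]{NV17}, in the form stated in \cite[Section 5]{NV18}}]\label{th_reif}
There are $\delta_R(n)>0$ and $C_R(n)$ with the following property. Let $0<r\le1$, let $\cC\subset B_1$ be a set whose points are at distance at least $r$ from each other, and let $\mu=\omega_kr^k\sum_{x\in\cC}\delta_x$. Suppose that every ball $B_\varrho(x')\subseteq B_2$ satisfies
\begin{equation}\label{eq_reif}
\int_{B_\varrho(x')}\int_0^\varrho\beta^k_\mu(x,s)^2\,\frac{ds}{s}\,d\mu(x)<\delta_R^2\,\varrho^k\,.
\end{equation}
Then $\#\cC\le C_R\,r^{-k}$.
\end{theorem}

\begin{remark}
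The case $k=0$ is elementary. For small $\delta_R$, the hypothesis then forces the points of $\cC$ to be at distance at least $1/4$ from each other.
\end{remark}

\section{Proof of the main theorems}\label{s_proof}

Until the end of Section \ref{ss_cov}, $V$ is any generalized varifold with \eqref{eq_F}.

\subsection{\texorpdfstring{$L^2$}{L2} subspace approximation theorem}

The following is the subspace approximation theorem of \cite{NV17,NV18}, with an explicit dependence on the lack of symmetry.

\begin{theorem}\label{th_beta}
Let $\eta>0$. Suppose that $D_{k+1}(x,r)\ge\eta$ and $C_0W(x,r)\le\eta/2$. Then every finite measure $\mu$ satisfies
\begin{equation}\label{eq_beta}
\beta^k_\mu(x,r)^2\le\frac{2nC_0}{\eta}\,r^{-k}\int_{B_r(x)}W(y,r)\,d\mu(y)\,.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $x=0$, $r=1$, and that $\mu$ is a probability measure on $B_1$. Let $\bar y$ be its barycenter. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\int(y-\bar y)\otimes(y-\bar y)\,d\mu$, with orthonormal eigenvectors $v_a$, and let $P$ be the span of $v_1,\dots,v_{k+1}$. For each $p$, with $N=N(p)$,
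\[
\int|p-y|_N^2\,d\mu(y)=|p-\bar y|_N^2+\sum_a\lambda_a|v_a|_N^2\ge\lambda_{k+1}|P|_N^2\,.
\]
We integrate over $p\in B_4$. Since $B_4\subset B_5(y)$ for $y\in B_1$, \eqref{eq_W} gives
\[
\lambda_{k+1}\int_{B_4}|P|_N^2\,d\nu\le C_0\int W(y,1)\,d\mu(y)\,.
\]
The integral on the left is at least $D_{k+1}(0,1)-C_0W(0,1)\ge\eta/2$. Finally, the plane $\bar y+\mathrm{span}(v_1,\dots,v_k)$ shows that $\beta_\mu^k(0,1)^2\le\sum_{a>k}\lambda_a\le n\lambda_{k+1}$.
\end{proof}

\subsection{Covering argument}\label{ss_cov}

We first cover a set on which the drop of $\hat\theta$ is small compared with the lack of symmetry. What matters is that the constants do not depend on $\eta$.

\begin{lemma}[Covering Lemma]\label{lemma_pack}
There are $\delta=\delta(n)\in(0,1)$ and $C_2(n)$ with the following property. Let $\eta>0$ and $0<r\le R$. Let $S\subseteq B_R(x_0)$ be a set such that every $x\in S$ satisfies $\dist(x,\partial\Omega)>20R$ and
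\begin{equation}\label{eq_pinch}
\hat\theta(x,R)-\hat\theta(x,r)\le\delta\eta\,,\qquad D_{k+1}(x,s)\ge\eta\quad\text{for all }s\in[r,R]\,.
\end{equation}
Then $S$ can be covered by at most $C_2(R/r)^k$ balls of radius $r$.
\end{lemma}

\begin{proof}
We may assume that $r\le R/100$. Let $\cC$ be a maximal subset of $S$ whose points are at distance at least $r$ from each other, so that the balls $B_r(x)$, $x\in\cC$, cover $S$. Let $\mu=\omega_kr^k\sum_{x\in\cC}\delta_x$ and $K=\omega_k\max\{3^n,C_R\}$. We prove by induction on $t=r,2r,4r,\dots$ that
\begin{equation}\label{eq_ind}
\mu(B_t(y))\le Kt^k\qquad\text{for all }y\in\R^n\,,
\end{equation}
as long as $t\le R/100$. The last step gives the lemma. For $t=r$ the estimate follows by comparing volumes.

Assume \eqref{eq_ind} for the radii $r,2r,\dots,t/2$. Covering larger balls by smaller ones, we get the rough estimate
\begin{equation}\label{eq_rough}
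\mu(B_s(y))\le C(n)Ks^k\qquad\text{for all }y\in\R^n\text{ and }r\le s\le4t\,.
\end{equation}
Fix $y_0$ and let $\bar\mu$ be the restriction of $\mu$ to $B_t(y_0)$. Let $x\in\spt\bar\mu$. For $s\le r$ the ball $B_s(x)$ contains no other point of $\cC$, so $\beta^k_{\bar\mu}(x,s)=0$. For $r<s\le2t$ we have $20s\le R$ and hence $W(x,s)\le\delta\eta$. So Theorem \ref{th_beta} applies, provided that $C_0\delta\le1/2$. Moreover, \eqref{eq_Wsum} gives $\int_r^{2t}W(x,s)\frac{ds}s\le3\delta\eta$.

Let $B_\varrho(x')\subseteq B_{2t}(y_0)$. If $\varrho\le r$, the left side of \eqref{eq_reif} vanishes for $\bar\mu$. Otherwise Fubini's theorem and \eqref{eq_rough} give
\begin{align*}
\int_{B_\varrho(x')}\int_0^\varrho\beta^k_{\bar\mu}(x,s)^2\,\frac{ds}s\,d\bar\mu(x)
&\le\frac{C}{\eta}\int_{B_{2\varrho}(x')}\int_r^\varrho\frac{\bar\mu(B_s(y))}{s^k}\,W(y,s)\,\frac{ds}s\,d\bar\mu(y)\\
&\le CK\delta\,\bar\mu(B_{2\varrho}(x'))\le C(n)K^2\delta\,\varrho^k\,.
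\end{align*}
Choose $\delta(n)$ so small that $C(n)K^2\delta<\delta_R^2$. Theorem \ref{th_reif}, rescaled to $B_t(y_0)$, then gives $\mu(B_t(y_0))\le\omega_kC_Rt^k\le Kt^k$.
\end{proof}

\subsubsection{Proof of Theorem \ref{th_cover}}

We divide the range of $\cE$ into intervals on which the Covering Lemma applies. Define
\begin{equation}
t_0=1\,,\qquad t_{i+1}=t_i-\frac{\delta}{4L}\,t_i^\sigma\,,\qquad\eta_i=\frac{t_{i+1}^\sigma}{L}\,.
\end{equation}
The sequence $t_i$ decreases to zero and $t_{i+1}\ge t_i/2$. Hence
\begin{equation}\label{eq_levels}
t_i-t_{i+1}\le\delta\eta_i\,.
\end{equation}
For $\tau\le1$, the interval $(\tau/2,\tau]$ contains at most $1+8\delta^{-1}L\tau^{1-\sigma}$ terms of the sequence. Summing over dyadic $\tau\ge t$, we see that the number $I_0$ of indices with $t_i\ge t$ satisfies
\begin{equation}\label{eq_I0}
I_0\le9\,\delta^{-1}L\,t^{1-\sigma}\log_2(2/t)\,.
\end{equation}

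Put $s_j=2^{-j}r_0$. To a point $x$ of the set \eqref{eq_slow} we attach the sequence $(i_0,\dots,i_J)$ defined by $\cE(x,s_j)\in(t_{i_j+1},t_{i_j}]$. It is nondecreasing and takes values in $\{0,\dots,I_0-1\}$. The number of such sequences is
\begin{equation}\label{eq_binom}
\binom{J+I_0}{I_0-1}\le\big(e\,(1+J/I_0)\big)^{I_0}\,.
\end{equation}

Fix one sequence, and let $S$ be the set of points to which it is attached. Split $\{0,\dots,J\}$ into the maximal blocks on which $i_j$ is constant. There are at most $I_0$ of them. Consider a block $\{a,\dots,b\}$ with value $i$, and let $x\in S$. For $s\in[s_b,s_a]$ we have $t_{i+1}<\cE(x,s)\le t_i$. So \eqref{eq_loj} and \eqref{eq_levels} give \eqref{eq_pinch} with $\eta=\eta_i$, $R=s_a$ and $r=s_b$. By Lemma \ref{lemma_pack}, the part of $S$ in any ball of radius $s_a$ is covered by $C_22^{k(b-a)}$ balls of radius $s_b$. If $b<J$, each of these is covered by $5^n$ balls of radius $s_{b+1}$, which is the first radius of the next block.

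Starting from $B_{r_0}(x_0)$ and going through the blocks in order, we cover $S$ by at most $(5^nC_2)^{I_0}2^{kJ}$ balls of radius $s_J$. We multiply this number by \eqref{eq_binom}. For $C\ge1$ the function $I\mapsto(C(1+J/I))^I$ is increasing, so the theorem follows from \eqref{eq_I0}. \qed

\subsubsection{Decay of the density outside a set of dimension \texorpdfstring{$k$}{k}}

\begin{corollary}\label{cor_decay}\
\begin{enumerate}[i)]
\item For every $x\in\cL^k$ outside a set of dimension at most $k$, there is $a>1$ such that $\cE(x,r)=O(|\log r|^{-a})$.
\item For each $\epsilon>0$ there is $\alpha=\alpha(n,L,\epsilon)>0$ such that $\cE(x,r)=O(r^{2\alpha})$ for every $x\in\bigcup_{r_0}\cL^k_{1,L,r_0}$ outside a set of dimension at most $k+\epsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
By taking countable unions, it is enough to work in one set $\cL^k_{\sigma,L,r_0}\cap B_{r_0}(x_0)$. Given numbers $t(J)$, let $A_J$ be the set \eqref{eq_slow} with $t=t(J)$. If for all large $J$ the set $A_J$ is covered by $2^{k'J}$ balls of radius $2^{-J}r_0$, then the set $A$ of points which lie in infinitely many $A_J$ has dimension at most $k'$. For $x\notin A$ we have $\cE(x,2^{-J}r_0)<t(J)$ for all large $J$, and monotonicity takes care of the intermediate radii.

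For i), choose $a>1$ with $a(\sigma-1)<1$. This is possible because $\sigma<2$. With $t(J)=J^{-a}$ we have $1\le I\le CJ^{a(\sigma-1)}\log(2J)$, and so $I\log(C_1(1+J/I))=o(J)$. By Theorem \ref{th_cover}, every $k'>k$ is admissible.

For ii), take $t(J)=2^{-2\alpha J}$. For $J\ge1/\alpha$ we have $I\le\vartheta J$, where $\vartheta=3C_1L\alpha$. So we may take
\[
k'=k+\vartheta\log_2\big(C_1(1+1/\vartheta)\big)\,,
\]
which is less than $k+\epsilon$ for small $\alpha$.
\end{proof}

\subsection{Uniqueness}

\subsubsection{Proof of Theorems \ref{th_intro} and \ref{th_var}}

By Corollary \ref{cor_L} and part ii) of Corollary \ref{cor_decay}, for each $\epsilon>0$ there are $\alpha(n,\gamma,\epsilon)>0$ and a set $Z_\epsilon$ with $\dim Z_\epsilon\le m-2+\epsilon$ such that $\cE(x,r)=O(r^{2\alpha})$ for all $x\notin Z_\epsilon$. Lemma \ref{lemma_dini} gives uniqueness and \eqref{eq_rate} at these points. This proves ii). The set $Z=\bigcap_{i\ge1}Z_{1/i}$ has dimension at most $m-2$, which proves i) and Theorem \ref{th_intro}. \qed

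\begin{remark}
Taking $t(J)=J^{-2}$ gives $I\le C\log(2J)$, and a covering of $A_J$ by $2^{(m-2)J}\exp(C\log^2(2J))$ balls. Hence $\cU(V)$ is null for the Hausdorff measure with gauge $r^{m-2}\exp\big(-C'(\log\log\frac1r)^2\big)$, for a suitable $C'=C'(n,\gamma)$.
\end{remark}

\subsubsection{Proof of Theorems \ref{th_tame} and \ref{th_maps} and of Corollary \ref{cor_hyp}}

By part i) of Corollary \ref{cor_decay} and Lemma \ref{lemma_dini}, uniqueness holds on $\cL^k$ outside a set of dimension at most $k$. Theorem \ref{th_tame} then follows from Proposition \ref{prop_tame}, and Theorem \ref{th_maps} from Proposition \ref{prop_maps}.

For Corollary \ref{cor_hyp} we use the standard theory in codimension one \cite[\S27 and \S37]{SimGMT}. Locally the current is a finite sum of area-minimizing boundaries, and its weight is the sum of their weights. So it is enough to treat one boundary. Its tangent cones are area-minimizing boundaries in $\R^{m+1}$. They have multiplicity one and are smooth outside a set of dimension at most $m-7$. Suppose that such a cone is invariant along an $(m-7)$-plane $P$. A singular point outside $P$ would produce a singular half-plane of dimension $m-6$, so there is none. Thus every point of the support is $(m-8)$-tame, and Theorem \ref{th_tame} applies. \qed

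\subsection{Regularity of the top stratum}

It remains to prove Corollary \ref{cor_C1a}. By Remark \ref{rem_sym}, we have $\liminf_{r\to0}D_{k+1}(x,r)>0$ for $x\in\cS^k(V)$. So $\cS^{m-2}(V)$ is a countable union of sets to which Lemma \ref{lemma_pack} applies with $k=m-2$, a fixed $R$ and all $r\le R$. This recovers the bound $\dim\cS^{m-2}(V)\le m-2$.

Let $x\in\cS^{m-1}(V)\setminus(\cS^{m-2}(V)\cup Z)$. The tangent cone at $x$ is unique and invariant along an $(m-1)$-plane $P_x$, and $W(x,r)=O(r^{2\alpha})$ for some $\alpha\in(0,1)$. Take a unit vector $v\in P_x$, and put $f=\phi(|p|^2/25)$ and $g=(p\cdot v)f$. Testing the first variation with $gv$ gives
\[
\int f|v|_N^2\,d\nu_{x,r}=\int\partial_vg\,d\nu_{x,r}-\int(p\cdot v)\langle Nv,\nabla f\rangle\,d\nu_{x,r}-\delta V_{x,r}(gv)\,.
\]
The first term on the right is $O(r^\alpha)$ by \eqref{eq_rate}, because $\int\partial_vg\,d\nu_x=0$. Since $\nabla f$ is a bounded multiple of $p$, the other two are $O(r^\alpha)$ by \eqref{eq_W}. It follows that the points under consideration are covered by countably many sets $A$, on each of which there are positive constants $\alpha,K,\eta,r_1$ such that
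\begin{equation}\label{eq_piece}
W(x,r)+\int_{B_4}|P_x|_N^2\,d\nu_{x,r}\le Kr^\alpha\,,\qquad D_m(x,r)\ge\eta\qquad\text{for }x\in A\,,\ r\le r_1\,.
\end{equation}

Fix such a set. Apply the lower bound in \eqref{eq_piece} to the plane $P_x\oplus\R v$, where $v\perp P_x$ is a unit vector. After decreasing $r_1$ we get $\int_{B_4}|v|_N^2\,d\nu_{x,r}\ge\eta/2$. Hence for every $v\in\R^n$
\begin{equation}\label{eq_coerc}
\frac\eta2\,|P_x^\perp v|^2\le2\int_{B_4}|v|_N^2\,d\nu_{x,r}+2Kr^\alpha|v|^2\,.
\end{equation}
Let $x,x'\in A$ with $0<r=|x'-x|\le r_1/2$. For $v=(x'-x)/r$ we have $|v|_N^2\le2|p|_N^2+2|p-v|_N^2$, so the integral in \eqref{eq_coerc} is at most $2C_0(W(x,r)+W(x',r))$. For a unit vector $v\in P_{x'}$ it is at most $2^mK(2r)^\alpha$, because $B_{4r}(x)\subset B_{8r}(x')$. Therefore
\[
|P_x^\perp(x'-x)|\le C|x'-x|^{1+\alpha/2}\,,\qquad|P_x-P_{x'}|\le C|x'-x|^{\alpha/2}\,.
\]
So near any point $x_0\in A$, the set $A$ is the graph of a function on a subset of $P_{x_0}$, and the planes $P_x$ make this function a Whitney jet of class $C^{1,\alpha/2}$. By Whitney's extension theorem \cite[Chapter VI]{Ste}, $A$ is locally contained in an $(m-1)$-dimensional submanifold of class $C^{1,\alpha/2}$. \qed

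\end{document}
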